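\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

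\begin{document}

\title{Special Lagrangian cones with loose links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed embedded special Legendrian surfaces in $\Sph^5$, of arbitrarily large genus, which are loose in the sense of Murphy. The proof is by gluing branched double covers of great spheres along Lawlor necks.
\end{abstract}

\maketitle

\section{Introduction}

A special Lagrangian cone in $\C^3$ with an isolated singularity is the cone over a closed embedded surface in $\Sph^5$, its link, which is both Legendrian and minimal. Such surfaces are called special Legendrian. The cones model the simplest singularities of special Lagrangian threefolds \cite{HL,J1}, and a basic problem is to decide which of them can be smoothed. Haskins and Pacini \cite{HP} found a cone in $\C^6$ which cannot be smoothed for topological reasons. They also showed that in $\C^3$ there are no obstructions of this soft kind: every cone has immersed Lagrangian smoothings of Maslov class zero. In dimension three one is therefore led to the finer invariants of the link which come from holomorphic discs.

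For one class of Legendrian surfaces these invariants are trivial. Murphy \cite{Mu} proved that the \emph{loose} Legendrians, those containing a certain local model, are classified by an $h$-principle and have vanishing contact homology. It is natural to ask whether the link of a special Lagrangian cone in $\C^3$ can be loose, or whether minimality forces some symplectic rigidity. The answer bears on any attempt to extend Floer theory to singular special Lagrangians, as envisaged in \cite{J2}, because a loose link has no augmentation.

One dimension lower minimality does force rigidity: a closed minimal Legendrian curve in $\Sph^3$ is a great circle, and this is not a stabilization. In $\Sph^5$ the link of the Harvey--Lawson cone was studied by Dimitroglou Rizell and Golovko \cite{DG}. It has no exact Lagrangian filling, but it is not loose. Many other special Legendrian tori are known \cite{H,CM}. Immersed examples of higher genus were constructed by Haskins and Kapouleas \cite{HK}, and embedded ones recently by Heller, Ouyang and Pedit \cite{HOP}. To our knowledge none of these is known to be loose. We show that loose links exist.

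\begin{mtheorem}\label{T:A}
There is an integer $d>0$ such that for every sufficiently large prime $N$ there is a closed connected embedded special Legendrian surface $\Sigma_N\subset\Sph^5$ of genus $dN+1$ which is loose.
\end{mtheorem}

\begin{mcorollary}\label{C:B}
The Legendrian contact homology of $\Sigma_N$ is zero, and $\Sigma_N$ has no exact Lagrangian filling. No exact embedded asymptotically conical special Lagrangian submanifold of $\C^3$, of any rate less than $2$, is asymptotic to the cone over $\Sigma_N$.
\end{mcorollary}

We make no claim about smoothings which are not exact.

We now outline the construction. A Legendrian surface near a great sphere is described by a function $f$ on the sphere, and to first order it is special Legendrian when $(\Delta+6)f=0$. If $f$ is two-valued, with square root branch points, the surface is a double cover of the sphere, and its Legendrian type is governed by the nodal graph of $f$ \cite{TZ}. Casals and Zaslow \cite[Prop.~4.24]{CZ} observed that a bridge in this graph makes the surface loose. We prove the local version we need, for a nodal graph with a loop, in \ref{P:loose}. We then find a solution with a loop on a hemisphere (see \ref{P:g}), and approximate it by a global solution $F$ with logarithmic singularities on the equator (see \ref{P:F}).

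Each singularity of $\eps F$ has to be replaced by a Lawlor neck \cite{La} leading to another sheet. For these sheets we use the images of the same double cover under a cyclic group of order $N$. This group lies in a circle subgroup of $\mathrm{SU}(3)$, chosen so that the great sphere meets its translates at many points of the equator (see \ref{L:circle}). The times at which the meetings occur have to be rounded to multiples of $\pi/N$. The rounding errors, which we can prescribe, determine the sizes of the necks (see \ref{L:match}).

It turns out that $\eps$ is of order $1/(N\log N)$. Each double cover is thus much thinner than the gap which separates it from the neighboring copies. This is why the final surface is embedded, and why no other copy passes through the loose chart.

The analytic scheme is that of \cite{HK}. A Legendrian surface built from spheres and necks is closed up by a rationality condition and corrected by a single function, the linearized equation is solved modulo a substitute kernel, and the nonlinear terms are estimated by rescaling. The matching of necks to a solution with logarithmic singularities follows Kapouleas's doubling construction \cite{K}. Branched special Lagrangians near a double cover were constructed by He \cite{He}, and our way of moving the branch points is a two-dimensional case of an argument of Donaldson \cite{D}. We use Runge approximation to prescribe a nodal set as Enciso and Peralta-Salas do in \cite{EP}.

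Section \ref{S:prelim} collects the facts we need about Legendrian surfaces. Section \ref{S:two} produces the two-valued solution with a loose chart. Section \ref{S:circle} describes the circle action and the function $F$. The initial surfaces are constructed in Section \ref{S:init} and the linearized equation is solved in Section \ref{S:lin}. In Section \ref{S:main} we correct the initial surfaces and prove that the resulting surfaces are embedded and loose. An appendix describes the Legendrian perturbations we use.

\subsection*{Notation and conventions}
We write points of $\C^3$ as $x+iy$ with $x,y\in\R^3$, and $\omega(u,v)=\Imag\sum\bar u_jv_j$. The standard basis is $e_1,e_2,e_3$, and $\Sph^2=\Sph^5\cap\R^3$. We call $e_1$ the north pole of $\Sph^2$, and use the coordinates
\[
x=(\cos\vartheta,\ \sin\vartheta\cos s,\ \sin\vartheta\sin s).
\]
The reflection $\diag(-1,1,1)$ is denoted by $\RR$, and $\Lcal=\Delta+6$ on $\Sph^2$. On a conformal branched cover of $\Sph^2$, with $dA$ the pulled back area form, we understand $\Lcal f\,dA$ to mean $d{*}df+6f\,dA$. This is a smooth elliptic operator also at the branch points.

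\section{Legendrian surfaces in $\Sph^5$}\label{S:prelim}

\subsection*{The special Legendrian condition}
We identify $\Sph^5$ with the set of rays in $\C^3$. A map $Y$ from a surface to $\C^3\setminus\{0\}$ then defines a Legendrian immersion when $\omega(Y,dY)=0$ and the real span $T$ of $Y,\partial_1Y,\partial_2Y$ has dimension three. We define the two-form
\[
\Upsilon(Y)=\Imag\det(Y,\partial_1Y,\partial_2Y)\,du^1\wedge du^2 .
\]
If $|Y|=1$, then $\Upsilon(Y)$ is $\sin\theta$ times the induced area form, where $\theta$ is the Lagrangian angle. The immersion is special Legendrian, for a suitable orientation, if and only if $\Upsilon(Y)=0$.

Given a function $f$ on a domain of $\Sph^2$, extend it homogeneously with degree two. Its \emph{graph} is the Legendrian immersion $x+i\nabla f$, for which
\begin{equation}\label{E:graph}
\Upsilon(x+i\nabla f)=(\Lcal f-\det D^2f)\,dA .
\end{equation}
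In this way the rays with $x\neq0$ are identified with the contact manifold $J^1\Sph^2$. The map $\DD_\eps(x+iy)=x+i\eps y$ is a contactomorphism of $\Sph^5$ which dilates the fibers of $J^1\Sph^2$, and
\begin{equation}\label{E:dilate}
\Upsilon(\DD_\eps Y)=\eps\Upsilon_1(Y)+\eps^3\Upsilon_3(Y),
\end{equation}
where $\Upsilon_1,\Upsilon_3$ do not depend on $\eps$. On graphs $\Upsilon_1=\Lcal f\,dA$.

For $X\in\mathfrak{su}(3)$ let $\mu_X(z)=\frac12\omega(z,Xz)$. On $\R^3$ this equals $\frac12x\cdot(\Imag X)x$. We recall a standard conservation law.

\begin{lemma}\label{L:moment}
If $Y$ is a Legendrian immersion of a closed oriented surface and $|Y|=1$, then $\int\mu_X(Y)\,\Upsilon(Y)=0$.
\end{lemma}

\begin{proof}
The two-form $\det(Xz,\cdot,\cdot)$ on $\C^3$ is closed because $X$ is traceless, so it is exact. The vector $Y$ and an orthonormal tangent frame form a unitary basis. The pull-back of the two-form is therefore $2i\mu_X(Y)\det(Y,\partial_1Y,\partial_2Y)\,du^1\wedge du^2$. Now take the real part.
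\end{proof}

\subsection*{Loose charts}
Let $\gamma_0$ be a Legendrian arc, properly embedded in a box $Q\subset J^1\R$, whose front is a zigzag. Let $V_R=\{|q|,|p|<R\}\subset T^*\R$. If $R$ is large enough in terms of $\gamma_0$ and $Q$, then the pair
\[
(Q\times V_R,\ \gamma_0\times\{p=0\})
\]
in $J^1\R^2$ is called a \emph{loose chart}. A connected Legendrian surface $\Sigma$ is \emph{loose} if $(U,U\cap\Sigma)$ is contactomorphic to a loose chart for some open set $U$ \cite{Mu}.

We always take $Q$ and $R$ larger than necessary. Nearby Legendrians differ by a small contact isotopy, so we have the following stability property. If $\Lambda_n\to\Lambda$ smoothly, with multiplicity one, on an open set containing the closure of a loose chart of $\Lambda$, then $\Lambda_n$ has a loose chart in that set for large $n$.

\section{Two-valued solutions}\label{S:two}

\subsection*{The double cover}
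Let $M$ be the double cover of $\Sph^2$ branched at $\pm e_1$. It has coordinates $(\vartheta,s)$ with $s\in\R/4\pi\Z$, and $\RR$ acts on it by $\vartheta\mapsto\pi-\vartheta$. The deck transformation is $\iota(s)=s+2\pi$. We call a function \emph{odd} or \emph{even} according to its behavior under $\iota$.

By separation of variables the eigenvalues of $-\Delta$ on odd functions are $\ell(\ell+1)$ with $\ell=\frac12,\frac32,\dots$. Hence $\Lcal$ is invertible on odd functions. Its kernel on $\RR$-invariant functions is $K=K_0\oplus K_1$, where
\[
K_0=\langle 2x_1^2-x_2^2-x_3^2,\ x_2^2-x_3^2\rangle,\qquad K_1=\langle x_2x_3\rangle .
\]

Let $z$ be the stereographic coordinate on $\Sph^2$ centered at a branch point. An odd solution of $\Lcal f=0$ near that point has an expansion
\begin{equation}\label{E:exp}
f=\sum_{m=\frac12,\frac32,\dots}\Real(c_mz^m)\,j_m(|z|^2),
\end{equation}
where $j_m$ is smooth on $[0,\infty)$ and $j_m(0)=1$. We call $f$ \emph{regular} if $c_{1/2}=0$ and $c_{3/2}\ne0$. In that case $f=\Real(z^{3/2}h)$, where $h$ is a smooth function of $z$ with $h(0)\neq0$. The graph of $f$ then extends across the branch point as a smooth Legendrian embedding in the coordinate $\sqrt z$. The zero set of $f$ divides a neighborhood of $z=0$ in $\Sph^2$ into three sectors.

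\begin{definition}
A \emph{monogon} of a regular odd solution $f$ is a closed disc $D\subset\Sph^2$ with the following properties. The branch point lies on $\partial D$, and near it $D$ is one of the three sectors. On the rest of $\partial D$ we have $f=0$ and $df\ne0$. In the interior of $D$ we have $f\neq0$.
\end{definition}

\subsection*{Monogons and loose charts}

\begin{prop}\label{P:loose}
If $f$ has a monogon $D$, then the graph of $f$ has a loose chart in the part of $J^1\Sph^2$ lying over any given neighborhood of $D$.
\end{prop}

\begin{proof}
We first reduce to a model. On $\C$, with $z=re^{is}$, let
\[
f_0=\Real\big(z^{3/2}(1-\bar z)\big)=r^{3/2}\cos\tfrac s2\,(2\cos s-1-r).
\]
Its zero set consists of the loop $r=2\cos s-1$ and the negative real axis, and $df_0\neq0$ on this set away from $0$.

Choose a thin disc neighborhood $U$ of $D$. In $U$ the zero set of $f$ consists of $\partial D$ and an arc from the branch point to $\partial U$. Near their branch points both $f$ and $f_0$ take the form $\pm\Real w^{3/2}$ in the smooth coordinate $w=zh^{2/3}$. We choose the cube roots so that both monogons become the sector $|\arg w|\le\pi/3$. The resulting local identification extends to a diffeomorphism $\Phi:U\to\C$ which matches the zero sets. Then $|f|=e^\psi|f_0\circ\Phi|$ for a smooth function $\psi$ on $U$. The diffeomorphism $(x,t)\mapsto(\Phi(x),e^{-\psi(x)}t)$ of the front spaces induces a contactomorphism $J^1U\to J^1\C$ which carries the graph of $f$ to the graph of $f_0$. It is thus enough to treat $f_0$.

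Write $z=\xi+i\eta=(u+iv)^2$, and let $p_\xi,p_\eta$ be the dual coordinates. On the graph of $f_0$ we have
\[
p_\eta=-v\big(\tfrac32+4u^2+\tfrac12(u^2+v^2)\big).
\]
Along $v=0$ the graph is the curve
\[
\gamma:\quad \xi=u^2,\qquad p_\xi=\tfrac12(3u-5u^3),\qquad f_0=u^3-u^5 .
\]
Apply the contactomorphism which keeps $\xi,p_\xi$ and replaces the other coordinates by
\[
q=np_\eta,\qquad p=-\eta/n,\qquad f_0-\eta p_\eta .
\]
Where $\xi$ and $q$ are bounded, $v=O(1/n)$ and $u$ is bounded. So as $n\to\infty$ the image of the graph converges smoothly, on compact subsets of $J^1\R^2$, to $\gamma\times\{p=0\}$.

The front of $\gamma$ is a cusp whose two branches cross once. One Reidemeister move of the first kind and one of the second turn it into a cusp with a zigzag on one branch. These moves are realized by a compactly supported contactomorphism $\Psi$ of $J^1\R$, which multiplies the contact form by some $e^\phi$. The contactomorphism $(w,q,p)\mapsto(\Psi(w),q,e^{\phi(w)}p)$ now shows that $\gamma\times\{p=0\}$ has a loose chart. The result follows by stability.
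\end{proof}

\begin{prop}\label{P:g}
There is a regular solution $g$, given by a finite sum \eqref{E:exp} at $e_1$ with real coefficients, which has a monogon in the open northern hemisphere.
\end{prop}

\begin{proof}
The slit hemisphere $\{0<\vartheta<\pi/2,\ |s|<\pi\}$ has first Dirichlet eigenvalue $15/4$, with eigenfunction $\cos\frac s2\,(\sin\vartheta)^{1/2}\cos\vartheta$. We can therefore find a closed disc with first eigenvalue less than $6$ which is symmetric under $s\mapsto-s$, agrees near $e_1$ with the sector $|s|\le\pi/3$, and away from $e_1$ has smooth boundary and lies in the slit hemisphere. Shrinking it by $z\mapsto tz$ we obtain such a disc $D$ with first eigenvalue exactly $6$.

Let $u>0$ be the first eigenfunction of $D$. By Hopf's lemma $du\ne0$ on $\partial D\setminus\{e_1\}$. Near $e_1$, separation of variables expresses $u$ as a series \eqref{E:exp} with $m=\frac32,\frac92,\dots$ and $c_{3/2}>0$. This series is a regular solution on a full neighborhood of the branch point. Let $E\subset M$ be the union of the two lifts of $D$ and a small closed disc about the branch point. We extend $u$ from $E$ to a smooth odd function on $M$. Then $\Lcal u$ vanishes to infinite order on $E$.

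For small $\delta$, multiply $\Lcal u$ by an even cut-off function which equals $1$ on the $\delta$-neighborhood of $E$ and vanishes outside the $2\delta$-neighborhood. The product is $O(\delta^n)$ in $C^l$, for all $n$ and $l$. Subtract from $u$ its odd preimage under $\Lcal$. The result solves the equation on the $\delta$-neighborhood of $E$.

The closed $\delta/2$-neighborhood of $E$ has connected complement. By the Lax--Malgrange theorem \cite{Lax,Ma}, our solution can be approximated on it in $C^l$, as well as we wish, by solutions on the plane $M\setminus\{-e_1\}$. We take the part of the approximation which is odd and invariant under $s\mapsto-s$, truncate its expansion, and drop the term with $m=\frac12$, which is $O(\delta^n)$. This gives a finite sum $g$ which is $O(\delta^n)$-close to $u$ in $C^l$ on the $\delta/2$-neighborhood of $E$. Near the branch point the corresponding functions $h$ are close as well. For small $\delta$, $g$ is therefore regular and has a monogon close to $D$.
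\end{proof}

\section{The circle action and the singular solutions}\label{S:circle}

\subsection*{The circle action}
Let $k\ge3$ be odd and $\beta\in(0,\pi/2)$. We define commuting elements of $\mathfrak{su}(3)$ by
\[
X_1=\diag(2i,-i,-i),\qquad
X_2=\begin{pmatrix}0&0&0\\0&i\sin\beta&-\cos\beta\\0&\cos\beta&-i\sin\beta\end{pmatrix},
\]
and we set $Z=kX_1+X_2$, $\GG_t=\exp(tZ)$ and $\mu=\mu_Z$. Then $\GG_t$ commutes with $\RR$, and $\GG_\pi$ is the identity. The real matrix $\Imag Z$ is invertible. On the equator
\[
\mu=\tfrac12(-k+\sin\beta\cos2s)<0 .
\]
The restrictions of $\mu_{X_1}$ and $\mu_{X_2}$ to $\Sph^2$ span $K_0$.

\begin{lemma}\label{L:circle}
For $t\in(0,\pi)$ the spheres $\Sph^2$ and $\GG_t\Sph^2$ meet only in the following two mutually exclusive cases.

(i). $\sin2kt=0$. They then meet exactly at $\pm e_1$.

(ii). $\sin kt=\pm\sin\beta\sin t$; we call the sign the \emph{type} of $t$. They then meet in exactly two antipodal points of the equator. If one of these has longitude $s$, it is the image under $\GG_t$ of the point of longitude $-s$ (type $+$) or $\pi-s$ (type $-$).

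There are $k-1$ times of each type. They depend smoothly on $\beta$, with
\begin{equation}\label{E:dt}
\mu(s)\,\frac{dt}{d\beta}=-\tfrac12\sin2s\neq0 .
\end{equation}
Different times in (ii) give different points. For fixed $\beta$, the points of each type become dense in the equator as $k\to\infty$.
\end{lemma}

\begin{proof}
We have $\GG_te_1=e^{2ikt}e_1$. Identify $\langle e_2,e_3\rangle_\R$ with $\C$ and put $w=\cos t+i\cos\beta\sin t$. For $q$ in this real plane
\begin{align*}
\Real\GG_tq&=\cos kt\;wq+\sin kt\sin\beta\sin t\;\bar q,\\
\Imag\GG_tq&=-\sin kt\;wq+\cos kt\sin\beta\sin t\;\bar q .
\end{align*}
Since $|w|^2=1-\sin^2\beta\sin^2t$, the second map has a kernel exactly in case (ii). In that case $\sin 2kt\ne0$ and $|w|=|\cos kt|$. The kernel is the line $\pm wq=\cos kt\;\bar q$, and on it $\GG_tq=\pm\bar q$. The intersection points therefore satisfy
\begin{equation}\label{E:s}
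e^{2is}=\pm w/\cos kt .
\end{equation}

At a root of $\sin kt\mp\sin\beta\sin t$ we have $|\cos kt|\ge|\cos t|$, so the derivative is nonzero and has the sign of $\cos kt$. Hence there is exactly one root in each interval $|kt-j\pi|<\pi/2$ with $1\le j\le k-1$. There are no other roots in $(0,\pi)$, because $|\sin kt|>\sin t$ on the two remaining end intervals. Implicit differentiation and \eqref{E:s} give $dt/d\beta=\sin2s/(k-\sin\beta\cos2s)$.

The other statements follow from \eqref{E:s}, because $\arg w$ increases from $0$ to $\pi$ on $(0,\pi)$ and the sign of $\cos kt$ alternates with $j$.
\end{proof}

\begin{definition}
A \emph{node} is a point $\nu\in M$ whose projection $x_\nu\in\Sph^2$ is one of the points in \ref{L:circle}.(ii). We write $s_\nu\in\R/4\pi\Z$ for its longitude, $t_\nu$ for its time, and $\Ncal$ for the set of the $8(k-1)$ nodes. The \emph{partner} $\nu^*$ of $\nu$ is the point of longitude $2\pi-s_\nu$ (type $+$) or $\pi-s_\nu$ (type $-$).
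\end{definition}

We have $\GG_{t_\nu}x_{\nu^*}=x_\nu$. So $\nu^*$ is a node of the same type as $\nu$, with $t_{\nu^*}=\pi-t_\nu$. The map $\nu\mapsto\nu^*$ is an involution commuting with $\iota$. It preserves $\cos2s_\nu$ and reverses the sign of $\sin2s_\nu$, so $\nu^*\neq\nu,\iota\nu$. Let
\[
\Acal=\{a\in\R^{\Ncal}:a_{\nu^*}=-a_\nu\},\qquad
\Acal_{odd}=\{a\in\Acal:a_{\iota\nu}=-a_\nu\}.
\]
The vector $\mathbf{s}=(\sin2s_\nu)$ belongs to $\Acal$. We call $a\in\Acal$ \emph{balanced} if $a\cdot\mathbf{s}=0$. All elements of $\Acal_{odd}$ are balanced.

\subsection*{The singular solutions}
We set $\beta_0=\pi/4$.

\begin{prop}\label{P:F}
If $k$ is large enough, there is $a^0\in\Acal_{odd}$, with no zero entries, which has the following property. For all $(a,\beta)$ near $(a^0,\beta_0)$ with $a$ balanced, there are an $\RR$-symmetric conformal double cover $M_{a,\beta}\to\Sph^2$, branched at two points near $\pm e_1$, and an $\RR$-invariant function $F$ on $M_{a,\beta}\setminus\Ncal$. They depend smoothly on $(a,\beta)$ and satisfy the following.

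(i). $\Lcal F=2\pi\sum_\nu a_\nu\delta_\nu$. In particular $F=a_\nu\log r+c_\nu+O(r)$ at distance $r$ from $\nu$, for some constant $c_\nu$.

(ii). The graph of $F$ is a smooth Legendrian embedding of $M_{a,\beta}\setminus\Ncal$.

(iii). This graph has a loose chart with compact closure in the part of $J^1\Sph^2$ over the open northern hemisphere.

(iv). The kernel of $\Lcal$ on $\RR$-invariant functions on $M_{a,\beta}$ is $K$.
\end{prop}

\begin{proof}
\emph{Step 1: point sources.} Take $\beta=\beta_0$. Extend the function $g$ of \ref{P:g} from the northern half of $M$ to an $\RR$-invariant function. Then $\Lcal g$ is a measure $\varrho(s)\,ds$ on the equator, where $\varrho$ is a finite combination of the functions $\cos ms$ with $m=\frac32,\frac52,\dots$. Thus
\[
\varrho(2\pi-s)=\varrho(s+2\pi)=-\varrho(s).
\]
For a node of type $+$ let $a_\nu=\varrho(s_\nu)\ell_\nu/2\pi$, where $\ell_\nu$ is half the distance between its two neighbors of type $+$. For a node of type $-$ let $a_\nu=0$. Then $a\in\Acal_{odd}$.

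As $k\to\infty$, the odd solution with source $2\pi\sum a_\nu\delta_\nu$ converges to $g$, smoothly on compact subsets of the northern half of $M$. It is invariant under $s\mapsto-s$, so its coefficient $c_{1/2}$ is real, and this coefficient tends to $0$. The same procedure applied to $\Real(z^{1/2})j_{1/2}$ gives weights for which $c_{1/2}\to1$. Subtracting a small multiple of these we obtain $a^1\in\Acal_{odd}$ whose solution is regular and still converges to $g$. By \ref{P:loose} and stability, its graph satisfies (iii) for large $k$.

\emph{Step 2: moving the branch points.} For small $b\in\C$ choose diffeomorphisms $\Phi_b$ of $\Sph^2$, smooth in $b$ and commuting with $\RR$, with $\Phi_0$ the identity. We require $\Phi_b$ to be the identity near the equator and, near $e_1$, a rotation taking $e_1$ to the point $z=b$. Composing the projection of $M$ with $\Phi_b$ gives a double cover with displaced branch points. The pull-backs of $\Lcal$ form a smooth family of elliptic operators on $M$, all invertible on odd functions. This will give (iv).

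Let $g_{a,\beta,b}$ be the odd solution whose source is the odd part of $2\pi\sum a_\nu\delta_\nu$. Suppose that its coefficient $c_{1/2}$ vanishes, and differentiate it in $b$ at a fixed point of $\Sph^2$. The derivative is an odd solution with no sources. It is bounded near the branch points, because the gradient of $g_{a,\beta,b}$ on $\Sph^2$ is bounded there. So the derivative is zero.

To first order in $b$, then, only the center of the expansion \eqref{E:exp} moves. Since $z^{3/2}=(z-b)^{3/2}+\frac32b(z-b)^{1/2}+\cdots$, the derivative of $c_{1/2}$ in $b$ at $(a^1,\beta_0,0)$ is multiplication by $\frac32c_{3/2}\ne0$. The implicit function theorem gives $b(a,\beta)$, for $(a,\beta)$ near $(a^1,\beta_0)$, such that the solution is regular. We call this solution $g_{a,\beta}$, and its domain $M_{a,\beta}$. We have also shown that the derivative of $g_{a,\beta}$ in a direction $v\in\Acal_{odd}$, at a fixed point of $\Sph^2$, is the odd solution $\Gamma_v$ with source $2\pi\sum v_\nu\delta_\nu$.

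\emph{Step 3: embeddedness.} The graph of $g_{a,\beta}$ is embedded if and only if $g_{a,\beta}$ and $dg_{a,\beta}$ have no common zero except for the branch points. By regularity there are no such zeros in two discs about $\pm e_1$, whose size does not depend on $k$.

We claim that if $k$ is large, then at $(a^1,\beta_0)$ the functions $\Gamma_v$, $v\in\Acal_{odd}$, have no common zero outside these discs. Let $G_x$ be the odd Green's function of $\Lcal$ with poles at $x$ and $\iota x$. If $x$ is a common zero, then $G_x(\nu)=G_x(\nu^*)$ for all $\nu$.

Suppose that this happens for a sequence $k\to\infty$, and let $x$ be a limit of the corresponding points. The nodes of both types become dense. So the restriction of $G_x$ to the equator is invariant under $s\mapsto2\pi-s$ and $s\mapsto\pi-s$, and hence under $\iota$. Being odd, it vanishes. In particular $x$ is not on the equator. On the half of $M$ not containing $x$, the function $G_x$ is then an odd solution with zero boundary values. By reflection it extends to an odd element of the kernel of $\Lcal$, so it is zero there. This contradicts unique continuation and proves the claim.

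We now fix $k$. The claim remains true for $a$ near $a^1$. Near any point outside the discs we can therefore choose linear coordinates $(a_1,a')$ on $\Acal_{odd}$ in which the equation $g_{a,\beta_0}(x)=0$ reads $a_1=\psi(x,a')$. A common zero of $g_{a,\beta_0}$ and $dg_{a,\beta_0}$ makes $a_1$ a critical value of $\psi(\cdot,a')$. By Sard's theorem the graph is embedded for almost every $a\in\Acal_{odd}$ near $a^1$.

Choose such an $a^0$ with no zero entries, so close to $a^1$ that (iii) still holds. The gradient of $g_{a^0,\beta_0}$ is large near every node, so embeddedness persists for $(a,\beta)$ near $(a^0,\beta_0)$.

\emph{Step 4: the even part.} The even part of the source descends to $\Sph^2$. It annihilates $x_1x_2$ and $x_1x_3$ because it is supported on the equator. It annihilates $K_0$ because $a\in\Acal$, and $K_1$ because $a$ is balanced. So it has a unique preimage under $\Lcal$ orthogonal to the harmonic quadratics, and this preimage is $\RR$-invariant. Let $F$ be its sum with $g_{a,\beta}$. Adding a single-valued function is a contactomorphism of the jet space away from the points $x_\nu$, so (ii) and (iii) hold for $F$.
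\end{proof}

\section{Construction of the initial surfaces}\label{S:init}

\subsection*{The necks}
At a node $\nu$ we use the positive orthonormal frame $f_0=x_\nu$, $f_1=e_1$, $f_2=x_\nu\times e_1$. Let $\alpha=\alpha_\nu=2kt_\nu$, so that $\sin\alpha\ne0$. Since $\GG_{t_\nu}\in\mathrm{SU}(3)$, it carries the frame at $\nu^*$ to $(f_0,e^{i\alpha}f_1,e^{-i\alpha}f_2)$. Each ray near $x_\nu$ contains exactly one point
\begin{equation}\label{E:coord}
(1+ih)f_0+W_1f_1+W_2f_2,\qquad W=(A_1+e^{i\alpha}B_1,\ A_2+e^{-i\alpha}B_2),
\end{equation}
with $h,A_j,B_j$ real. We put $A=A_1+iA_2$ and $B=B_1+iB_2$. The spheres $\Sph^2$ and $\GG_{t_\nu}\Sph^2$ are given by $h=B=0$ and $h=A=0$.

For real $\tau\neq0$ and $c$, the \emph{neck with parameters} $(\tau,c)$ is the surface
\begin{equation}\label{E:neck}
AB=\frac{\tau}{\sin\alpha},\qquad h=2\tau\log|A|+2c-\tau .
\end{equation}
Its projection to the $W$ coordinates is a Lawlor neck. We write $\rho=\max(|A|,|B|)$. By the \emph{potential} of a graph over either sphere we mean the restriction of its homogeneous function to the affine plane tangent to that sphere at $x_\nu$. We denote the linear coordinate on this plane by $X$.

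\begin{lemma}\label{L:neck}
The neck is Legendrian and $\RR$-invariant, and its projection to $W$ is conformal in $A$. With respect to the metric $|dA/A|^2$ it satisfies $\Upsilon=O((|h|+|\tau|)\rho^2)$. Its two ends are graphs over $\Sph^2$ and $\GG_{t_\nu}\Sph^2$, with potentials
\[
\tau\log|X|+c+O(\tau^2|X|^{-2}),\qquad -\tau\log|X|+c^*+O(\tau^2|X|^{-2}),
\]
where $c^*=c+\tau(\log|\tau/\sin\alpha|-1)$.
\end{lemma}

\begin{proof}
Let $Y$ be the point \eqref{E:coord}. Identifying $\R^2$ with $\C$ we have $\Real W=A+B\cos\alpha$ and $\Imag W=\bar B\sin\alpha$. It follows that
\begin{gather*}
\omega(Y,dY)=dh+\sin\alpha\,\Real(A\,dB-B\,dA),\\
\Imag(dW_1\wedge dW_2)=-\sin\alpha\,\Imag(dA\wedge dB),\\
|dW|^2=|dA|^2+|dB|^2+2\cos\alpha\,\Real(dA\,d\bar B).
\end{gather*}
On the neck the first two vanish and the third is a multiple of $|dA|^2$. The reflection $\RR$ acts by $(A,B)\mapsto(-\bar A,-\bar B)$. The bound on $\Upsilon$ follows from
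\[
\Upsilon(Y)=\Imag\big[(1+ih)\,dW_1\wedge dW_2-i\,dh\wedge(W_1dW_2-W_2dW_1)\big].
\]

A graph with potential $U$ has $X=\Real W$, $\nabla U=\Imag W$ and $h=2U-X\cdot\nabla U$. On the end where $|A|\gg|B|$ this gives
\[
U=\tfrac12(h+\tau)+O(\tau^2|A|^{-2}).
\]
On the other end the roles of $A$ and $B$ are exchanged and $\alpha$ changes sign, so $U=\frac12(h-\tau)+O(\tau^2|B|^{-2})$. It remains to substitute $\log|A|=\log|\tau/\sin\alpha|-\log|B|$.
\end{proof}

\subsection*{Matching}
Let $\lambda$ be a large constant, which is fixed in the next lemma, and let $N>2k$ be a large prime. We define a small $\eps>0$ by
\begin{equation}\label{E:eps}
\eps L=\lambda/N,\qquad\text{where}\quad L=|\log\eps| .
\end{equation}
The symbols $O$ and $o$ refer to $N\to\infty$. Note that $\eps\log L=o(1/N)$.

\begin{lemma}\label{L:match}
If $\lambda$ is large enough, then for all large $N$ there are integers $0<n_\nu<N$ with $n_{\nu^*}=N-n_\nu$, an angle $\beta=\beta_0+O(1/N)$, and a balanced $a\in\Acal$, with the following properties. The pair $(a,\beta)$ lies in a fixed compact subset of the neighborhood in \ref{P:F}, on which $a_\nu\ne0$ and $a_\nu\neq a_{\iota\nu}$ for all $\nu$. The numbers $\hat t_\nu=\pi n_\nu/N-t_\nu$ are $O(\eps L)$, and
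\begin{equation}\label{E:match}
\hat t_\nu\,\mu(x_\nu)+\eps(c_{\nu^*}-c_\nu)=\eps a_\nu\Big(\log\Big|\frac{\eps a_\nu}{\sin\alpha_\nu}\Big|-1\Big).
\end{equation}
\end{lemma}

\begin{proof}
By rounding we can choose the $n_\nu$ so that at $\beta=\beta_0$
\[
-\mu(x_\nu)(\pi n_\nu-Nt_\nu)=\lambda a^0_\nu+r_\nu,
\]
where $r\in\Acal$ is bounded independently of $\lambda$ and $N$. Put $\beta=\beta_0+\sigma/N$. When $a$ is not balanced, define the $c_\nu$ by using its orthogonal projection to the balanced vectors.

Divide \eqref{E:match} by $\eps L$ and use \eqref{E:dt}. The equations to be solved become
\[
a=a^0+\lambda^{-1}\big(r-\tfrac12\sigma\,\mathbf{s}\big)+o(1),\qquad a\cdot\mathbf{s}=0 .
\]
The error term takes values in $\Acal$, is continuous, and is uniformly small for $a$ near $a^0$ and $\sigma$ bounded. Without it the system has the unique solution
\[
\sigma=2\,r\cdot\mathbf{s}/|\mathbf{s}|^2,\qquad a=a^0+\lambda^{-1}r^\perp,
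\]
where $r^\perp$ is the component of $r$ orthogonal to $\mathbf s$. Here $|\sigma|\le C$ and $|a-a^0|\le C/\lambda$, with $C$ independent of $\lambda$ and $N$. We fix $\lambda$ large. Brouwer's fixed point theorem then solves the full system for large $N$.
\end{proof}

From now on $(a,\beta)$ is as in \ref{L:match}, $M$ stands for $M_{a,\beta}$, and constants are independent of $N$.

\subsection*{The parametrizing surface}
Near each node we use the stereographic coordinate given by its frame, scaled to be isometric at the node. Take copies $M^j$ of $M$ indexed by $j\in\Z/N\Z$. For each $\nu$ and $j$ call this coordinate $A$ at $\nu\in M^j$, and $B$ at $\nu^*\in M^{j+n_\nu}$. We connect these two copies by identifying points with
\[
AB=\eps a_\nu/\sin\alpha_\nu .
\]
The circle $|A|=|B|$ is the dividing line between the two copies. The result is a closed Riemann surface $M_N$, with actions of $\Z/N\Z$ and $\RR$. It is connected because $N$ is prime. Its Euler characteristic is $N(2-8(k-1))$, so its genus is
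\begin{equation}\label{E:genus}
(4k-5)N+1 .
\end{equation}

Fix a small $r_0$. We call the cylinders $\{|A|,|B|\le r_0\}$ the \emph{extended necks}. We set $\rho=\max(|A|,|B|)$ on them and $\rho=r_0$ elsewhere, so that $\rho\ge c\sqrt\eps$.

Let $\chi$ be an invariant conformal metric on $M_N$ which equals $|dA/A|^2$ on the extended necks, is round on the bands $\{\frac13<|x_1|<\frac23\}$, and elsewhere varies in a compact family of smooth metrics. The extended necks then have length $L+O(1)$. We write $\|\cdot\|_l$ for the supremum of the $C^{l,1/2}$ norms on balls of $\chi$ of a small fixed radius. Error terms below are understood together with their derivatives with respect to $\chi$. All functions on $M_N$ are assumed invariant under $\Z/N\Z$ and $\RR$.

\subsection*{The initial immersions}
We define a Legendrian immersion $Y:M_N\to\Sph^5$ which intertwines the shift of the index by $j$ with $\GG_{\pi j/N}$, and commutes with $\RR$. On the part of $M^0$ where $\rho\ge2\eps^{1/4}$ it is the graph of $\eps F$. For one node $\nu$ from each pair of partners, consider the extended neck attached to $\nu\in M^0$. On its part where $\rho\le\eps^{1/4}$, we let $Y$ be the neck \eqref{E:neck} with parameters $(\eps a_\nu,\eps c_\nu)$.

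Two annuli remain, on which $\rho$ is comparable to $\eps^{1/4}$. On the one in $M^0$, the potentials of the neck and of $\eps F$ differ by $O(\eps^{5/4})$, by \ref{L:neck} and \ref{P:F}.(i).

On the other one, the outer piece is the image of the graph of $\eps F$ near $\nu^*$ under $\GG_{t_\nu}\GG_{\hat t_\nu}$. Under the flow $\GG_t$ the function $f$ defining a graph evolves by $\partial_tf=\mu(x+i\nabla f)$. The outer piece is therefore a graph over $\GG_{t_\nu}\Sph^2$ with potential
\[
-\eps a_\nu\log|X|+\eps c_{\nu^*}+\hat t_\nu\,\mu(x_{\nu})+O(\eps^{5/4}L).
\]
By \eqref{E:match} and \ref{L:neck}, this agrees with the potential of the neck up to $O(\eps^{5/4}L)$.

On both annuli we interpolate between the two potentials with a radial cut-off function. We do the same with the two parametrizations, whose relative difference is $O(\eps^{1/2})$. Finally we normalize so that $|Y|=1$.

\begin{lemma}\label{L:error}
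We have $\|\Upsilon(Y)/dA_\chi\|_0\le C\eps^{5/4}L$. Outside fixed small discs about the branch points, the induced metric is comparable to $\rho^2\chi$ and conformal to $\chi$ up to a relative error $O(\eps^{1/2})$, and the Lagrangian angle is $O(\eps^{3/4}L)$.
\end{lemma}

\begin{proof}
On the graph of $\eps F$ we have $\Upsilon=\eps^3\Upsilon_3$ by \eqref{E:dilate}, where $\Upsilon_3$ is evaluated on the graph of $F$. This is smooth across the branch points. Near the nodes $\det D^2F=O(L\rho^{-4})$. So $\Upsilon/dA_\chi=O(\eps^3L\rho^{-2})$, and the induced metric differs from the round one by a relative error $O(\eps^2L^2+\eps^2\rho^{-4})$.

Where $\rho\le2\eps^{1/4}$ the neck has $h=O(\eps L)$. By \ref{L:neck} it has $\Upsilon/dA_\chi=O(\eps L\rho^2)$. Its metric in $\Sph^5$ differs from $|dW|^2$ by a relative error $O(\eps^{1/2})$.

The interpolation changes the potential by $O(\eps^{5/4}L)$. By \eqref{E:graph} it changes $\Upsilon/dA_\chi$ by a term of the same order. Dividing by $\rho^2$ in each region gives the bound on the angle.
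\end{proof}

\section{The linearized equation}\label{S:lin}

\subsection*{The operator}
We perturb $Y$ as in Appendix \ref{A:pert}, and so we need a field $P$ of Lagrangian complements to $T$. Outside small discs about the branch points we take $P=iT$.

On slightly larger discs write $Y=\DD_\eps\widehat Y_\eps$. Here $\widehat Y_\eps$ is smooth in $\eps\ge0$, and $\widehat Y_0$ is the graph of $F$. Away from the branch points $\DD_\eps^{-1}(iT)$ is smooth in $\eps$ and equals $i\R^3$ at $\eps=0$. We extend it over the small discs, equivariantly and smoothly in $\eps\geq0$, as a field $\widehat P_\eps$ of complements for $\widehat Y_\eps$. We then set $P=\DD_\eps\widehat P_\eps$.

We define
\[
\Fcal(\varphi)=\Upsilon(Y_\varphi)/dA_\chi .
\]
This operator preserves the symmetries; note that $\RR$ reverses both $\Upsilon$ and the orientation. We also define $\Lcal_\chi=\Delta_\chi+6\,dA/dA_\chi$, where on each copy $M^j$ the form $dA$ is pulled back from $\Sph^2$. On the extended necks $\Lcal_\chi=\Delta_\chi+O(\rho^2)$.

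\begin{lemma}\label{L:F}
(i). $\|\Fcal'(0)\varphi-\Lcal_\chi\varphi\|_0\le C\eps^{1/2}\|\varphi\|_2$.

(ii). If $\|\varphi\|_2,\|\psi\|_2\le c\,\eps$, then $Y_\varphi$ and $Y_\psi$ are Legendrian immersions and
\[
\|\Fcal(\varphi)-\Fcal(\psi)-\Fcal'(0)(\varphi-\psi)\|_0\le C\eps^{-1}(\|\varphi\|_2+\|\psi\|_2)\,\|\varphi-\psi\|_2 .
\]
\end{lemma}

\begin{proof}
Away from the branch points use \ref{P:pert}.(ii),(iii) together with \ref{L:error} and $\rho^2\ge c\eps$. Where $\rho\le2\eps^{1/4}$, the zeroth order terms of both operators are $O(\eps^{1/2})$.

Near the branch points $Y_\varphi=\DD_\eps\big((\widehat Y_\eps)_{\varphi/\eps}\big)$. By \eqref{E:dilate}, $\eps^{-1}\Fcal(\varphi)$ is thus a smooth function of $\eps$ and the two-jet of $\varphi/\eps$. By \ref{P:pert}.(i) its linearization at $\eps=0$ is $\Lcal_\chi$ away from the branch point, and by continuity everywhere. Both statements follow.
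\end{proof}

\subsection*{Solving modulo the substitute kernel}
Of the kernel $K$, only $K_0$ survives approximately on $M_N$. The function $\kappa=x_2x_3$ takes opposite values at the two ends of each neck, and this removes it from the kernel.

Fix an even cut-off function $\psi_0(x_1)\ge0$, not identically zero and supported in the bands. The \emph{substitute kernel} is $\mathcal{K}=\psi_0K_0$, with a fixed norm $|\cdot|$. Note that it is $L^2$-orthogonal to $\kappa$.

\begin{prop}\label{P:lin}
For large $N$ and every $E\in C^{0,1/2}(M_N)$, there are unique $\varphi\in C^{2,1/2}(M_N)$ and $w\in\mathcal K$ with $\varphi\perp\mathcal K$ and $\Lcal_\chi\varphi=E+w$. They satisfy
\[
\|\varphi\|_2+|w|\le CL^3\|E\|_0 .
\]
The same holds with $\Fcal'(0)$ in place of $\Lcal_\chi$.
\end{prop}

\begin{proof}
The last statement follows from the first and \ref{L:F}.(i). The problem has index zero, so by the Schauder estimates it is enough to bound $\sup|\varphi|+|w|$.

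If the bound fails, there is a sequence $N\to\infty$ with $\sup|\varphi|+|w|=1$ and $\|E\|_0=o(L^{-3})$. We pass to a subsequence along which $(a,\beta)$ and $w$ converge, and $\varphi$ converges on compact subsets of $M\setminus\Ncal$. The limit $\varphi_\infty$ is bounded, so it extends across the nodes and solves $\Lcal\varphi_\infty=w_\infty$ on $M$. Pairing with $K_0$ gives $w_\infty=0$. By \ref{P:F}.(iv) and $\varphi_\infty\perp\mathcal K$, we have $\varphi_\infty=c\kappa$ for some constant $c$.

On the extended neck from $\nu$ to $\nu^*$ let $t=-\log|A|$. There
\[
\Delta_\chi\varphi=O(\rho^2)+o(L^{-3}).
\]
By the maximum principle, on $\{\rho\le\delta\}$ the function $\varphi$ is within $O(\delta)+o(1)$ of the affine function of $t$ which interpolates between $c\kappa(\nu)$ and $c\kappa(\nu^*)$. Since $\sup|\varphi|\to1$, it follows that $c\neq0$.

Let $\bar\varphi(t)$ be the mean of $\varphi$ over the meridians. On $\{\rho\le L^{-2}\}$ the equation shows that $\bar\varphi'$ varies by $o(L^{-2})$. This part of the neck omits only a length $O(\log L)$ at each end. Hence on it
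\[
L\bar\varphi'\to c\kappa(\nu^*)-c\kappa(\nu)=-2c\kappa(\nu).
\]

Now apply Green's identity to $\varphi$ and $\kappa$ on $M^0\cap\{\rho\ge L^{-2}\}$. Since $\Lcal\kappa=0$ and $w\perp\kappa$, the interior term is $o(L^{-2})$. The boundary term at $\nu$ is $2\pi\kappa(\nu)\bar\varphi'+O(L^{-2})$. Multiplying by $L$ we obtain $c\sum_\nu\kappa(\nu)^2=0$. But $\kappa(\nu)=\frac12\sin2s_\nu\ne0$, a contradiction.
\end{proof}

\section{The main results}\label{S:main}

\subsection*{Correcting the initial surfaces}

\begin{theorem}\label{T:exist}
For every large prime $N$ there is a smooth $\varphi$ with $\|\varphi\|_2\le\eps^{6/5}$ such that $Y_\varphi$ is special Legendrian.
\end{theorem}

\begin{proof}
Let $\|\varphi\|_2\le\eps^{6/5}$. By \ref{P:lin} there are unique $\varphi'\perp\mathcal K$ and $w\in\mathcal K$ with
\[
\Fcal'(0)\varphi'=\Fcal'(0)\varphi-\Fcal(\varphi)+w .
\]
By \ref{L:error} and \ref{L:F} we have
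\[
\|\varphi'\|_2\le CL^3(\eps^{5/4}L+\eps^{7/5})\le\eps^{6/5},
\]
and the map $\varphi\mapsto\varphi'$ has Lipschitz constant at most $CL^3\eps^{1/5}$. So it has a fixed point, for which $\Fcal(\varphi)=w$. By elliptic regularity $\varphi$ is smooth.

We apply \ref{L:moment} to $Y_\varphi/|Y_\varphi|$ with $X=X_1$ and $X=X_2$. These matrices commute with $\GG_t$, so all $N$ copies contribute equally, and
\[
\int_{M^0}|Y_\varphi|^{-5}\mu_{X_l}(Y_\varphi)\,w\,dA_\chi=0\qquad(l=1,2).
\]
On the support of $\psi_0$ the functions $|Y_\varphi|^{-5}\mu_{X_l}(Y_\varphi)$ converge to a basis of $K_0$. The pairing between $K_0$ and $\mathcal K$ is nondegenerate, so $w=0$ for large $N$.
\end{proof}

We write $\Yt=Y_\varphi/|Y_\varphi|$ and $\Sigma_N=\Yt(M_N)$. It is enough to prove the remaining statements along an arbitrary sequence $N\to\infty$ for which $a$ converges. Let $F_\infty$ be the limit of $F$; it satisfies \ref{P:F}. We have $\varphi=o(\eps)$, so by elliptic regularity
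\begin{equation}\label{E:conv}
\DD_\eps^{-1}\Yt|_{M^0}\ \longrightarrow\ \text{the graph of }F_\infty,
\end{equation}
smoothly on compact subsets of $M\setminus\Ncal$, as maps to the space of rays.

\subsection*{Embeddedness}

\begin{lemma}\label{L:sep}
Suppose that $m\in M_N$ is a sequence of points such that $\Imag\Yt(m)=O(\eps)$, and that $\Yt(m)$ converges to a point $x\in\Sph^2$ which is none of the limits of the $x_\nu$. Then $m\in M^0$ for large $N$.
\end{lemma}

\begin{proof}
Write $\Yt(m)=\GG_t\Yt(m')$ with $m'\in M^0$, $t\in\frac\pi N\Z$ and $|t|\le\pi/2$. We may assume that $t\to t_\infty$ and $\Yt(m')\to x'\in\Sph^2$. By \ref{L:circle}, either $t_\infty=0$, or $\sin2kt_\infty=0$ and $x'=\pm e_1$. In both cases $m'$ stays away from the nodes, so $\Imag\Yt(m')=O(\eps)$.

If $t_\infty\neq0$, the first coordinate gives $\sin2kt=O(\eps)$. This is impossible, because $N$ is prime to $2k$ and so $|\sin2kt|\ge c/N$. If $t_\infty=0$, then
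\[
\Imag\Yt(m)=t\,(\Imag Z)x+o(t)+O(\eps).
\]
Since $\Imag Z$ is invertible, $t=O(\eps)=o(1/N)$. Hence $t=0$.
\end{proof}

\begin{prop}\label{P:emb}
For large $N$, $\Yt$ is an embedding.
\end{prop}

\begin{proof}
Suppose that $\Yt(m)=\Yt(m')$ with $m\neq m'$ along a sequence. By symmetry we may assume that $m'\in M^0$. If $m'$ stays away from the nodes, then $m\in M^0$ by \ref{L:sep}. This contradicts \eqref{E:conv} and \ref{P:F}.(ii). So we may assume that $m'$ tends to a node $\nu'$.

By \ref{L:circle}, the copy containing $m$ has index $j$ with $\pi j/N$ tending to $0$ or to the limit of $t_{\nu'}$, modulo $\pi$. In the first case $m$ tends to a node over $x_{\nu'}$, and in the second to the partner of such a node. In both cases we can write
\[
\Yt(m')=\GG_t\Yt(m''),\qquad t\in\tfrac\pi N\Z,\qquad t\to0,
\]
where $m''$ is a translate of $m$ lying on the extended neck attached to $\nu\in M^0$, with $\nu=\nu'$ or $\nu=\iota\nu'$. Both $\rho(m')$ and $\rho(m'')$ tend to $0$.

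We use the coordinates \eqref{E:coord} at $x_\nu=x_{\nu'}$. There $\GG_t$ changes $h$ by $t(2\mu(x_\nu)+o(1))$, and changes $(A,B)$ by $O(t)$. The correction $\varphi$ changes $h$ by $O(\eps^{6/5})$, and $(A,B)$ by $O(\eps^{6/5}/\rho)$. From the construction of $Y$, the image of the extended neck at $\nu$ therefore satisfies
\begin{equation}\label{E:in}
h=O(\eps L),\qquad AB=\frac{\eps a_\nu}{\sin\alpha_\nu}+O(\eps L\rho)+o(\eps).
\end{equation}
The term $O(\eps L\rho)$ accounts for the displacement by $\GG_{\hat t_\nu}$. On the part in $M^0$ where $\rho\ge L^{-2}$, which is close to the graph of $\eps F$, we have the better estimates
\begin{equation}\label{E:out}
h=O(\eps\log L),\qquad AB=\frac{\eps a_\nu}{\sin\alpha_\nu}+O(\eps\rho)+o(\eps).
\end{equation}
The same holds for $\nu'$, and $\alpha_{\nu'}=\alpha_\nu$.

Comparing the values of $h$ gives $t=O(\eps L)=o(\rho)$. So the $(A,B)$ coordinates of $\Yt(m')$ and $\Yt(m'')$ differ by $o(\rho)$.

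We show next that $\nu=\nu'$. If $\rho(m')\geq2L^{-2}$, then \eqref{E:out} applies to both points. It gives first $t=O(\eps\log L)=o(1/N)$, so that $t=0$, and then $a_\nu-a_{\nu'}=o(1)$. If $\rho(m')\le2L^{-2}$, then \eqref{E:in} gives $a_\nu-a_{\nu'}=O(L\rho)+o(1)=o(1)$. In both cases $\nu=\nu'$ by \ref{L:match}.

The two points thus lie on the same extended neck. As $\rho\to0$, its projection to $(A,B)$ differs from the curve $AB=\eps a_\nu/\sin\alpha_\nu$ by $o(\rho)$, together with its $\chi$-derivatives. Hence $m'$ and $m''$ are joined on the neck by a path whose projection has length $O(|t|)$. The Legendrian condition gives $|dh|\le C\rho\,|d(A,B)|$, so the values of $h$ at the two points differ by $O(\rho|t|)$. They also differ by $t(2\mu(x_\nu)+o(1))$, and $\mu(x_\nu)\neq0$. Therefore $t=0$ and $m=m''=m'$, a contradiction.
\end{proof}

\subsection*{The main theorem}

\begin{proof}[Proof of Theorem \ref{T:A}]
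By \ref{T:exist}, \ref{P:emb} and \eqref{E:genus}, $\Sigma_N$ is a closed connected embedded special Legendrian surface of genus $dN+1$, where $d=4k-5$.

By \ref{P:F}.(iii) the graph of $F_\infty$ has a loose chart whose closure lies in an open set $U$, with compact closure in the part of $J^1\Sph^2$ over the open northern hemisphere. The unit vectors in $\DD_\eps U$ have imaginary part $O(\eps)$ and stay away from the equator. By \ref{L:sep}, for large $N$ the only points of $\Sigma_N$ in $\DD_\eps U$ are those coming from $M^0$.

It now follows from \eqref{E:conv} that $\DD_\eps^{-1}\Sigma_N$ converges in $U$ to the graph of $F_\infty$, smoothly and with multiplicity one. By stability it has a loose chart for large $N$. Since $\DD_\eps$ is a contactomorphism of $\Sph^5$, the surface $\Sigma_N$ is loose.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:B}]
A loose Legendrian in the standard contact sphere has zero contact homology and no exact Lagrangian filling \cite[\S5]{Mu}.

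Suppose that an exact embedded special Lagrangian is asymptotic to the cone over $\Sigma_N$ at a rate less than $2$. Its end is then the graph of a closed one-form over the cone, in a dilation invariant Lagrangian neighborhood \cite{J1}. Exactness makes this form equal to $df$ for a function $f$, with $\nabla^lf=o(r^{2-l})$ for $l\le2$. Cutting off $f$ at a large radius produces an exact embedded Lagrangian which agrees with the cone outside a ball. This is an exact filling of $\Sigma_N$, which is impossible.
\end{proof}

\appendix

\section{Legendrian perturbations}\label{A:pert}

Let $Y$ be a Legendrian immersion, so that $T$ is a field of Lagrangian subspaces of $\C^3$. Let $P$ be a smooth field of Lagrangian complements to $T$. The Lagrangian complements of a given Lagrangian subspace form an affine space, so such fields can be extended, patched and averaged.

Given a function $\varphi$, we define a section $V$ of $P$ by
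\begin{equation}\label{E:V}
\omega(Y,V)=2\varphi,\qquad\omega(dY,V)=d\varphi+\tfrac12\omega(V,dV).
\end{equation}
Because $P$ is Lagrangian, $\omega(V,dV)$ is a quadratic expression in $V$ which involves no derivatives of $V$. The left sides of \eqref{E:V} define an isomorphism from $P$ to the space of one-jets. So for small $\varphi$ there is a unique small solution $V$, and it is a smooth function of the one-jet of $\varphi$. We set $Y_\varphi=Y+V$. Then
\[
\omega(Y_\varphi,dY_\varphi)=2\,d\varphi-2\omega(dY,V)+\omega(V,dV)=0,
\]
so $Y_\varphi$ is Legendrian. The form $\Upsilon(Y_\varphi)$ is a smooth function of the two-jet of $\varphi$.

\begin{prop}\label{P:pert}
(i). If $Y$ is the graph of a solution of $\Lcal f=0$, then for any $P$ the linearization of $\Upsilon_1(Y_\varphi)$ at $\varphi=0$ is $\Lcal\varphi\,dA$.

(ii). If $|Y|=1$ and $P=iT$, then the linearization of $\Upsilon(Y_\varphi)$ is
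\[
\big(\cos\theta\,(\Delta_Y+6)\varphi-\sin\theta\,\langle d\theta,d\varphi\rangle_Y\big)\,dA_Y,
\]
where the subscript refers to the induced metric.

(iii). In the situation of (ii), suppose that the domain is the unit disc. Suppose also that for some constant $\rho\in(0,1]$, the map $\rho^{-1}dY$ is bounded in $C^4$ and the induced metric is at least $c\rho^2$ times the Euclidean one. Then $\Upsilon(Y_\varphi)=\rho^2H(\rho^{-2}\varphi)$. Here $H$ is a smooth function of the two-jet, whose domain and derivatives are controlled by these bounds alone.
\end{prop}

\begin{proof}
(i). If $P=i\R^3$, then $Y_\varphi$ is the graph of $f+\varphi$. Changing $P$ changes the linear part of $V$ by a section of $T$. This is an infinitesimal reparametrization and rescaling of $Y$, which preserves the equation $\Upsilon_1=0$.

(ii). The linear part of $V$ is $i$ times the gradient on the cone of the degree two extension of $\varphi$. The variation of the complex determinant is $e^{i\theta}dA_Y$ times the complex trace of $dV$ along the cone. The imaginary part of this trace is the Laplacian of the extension, which is $(\Delta_Y+6)\varphi$. The real part is the first variation of volume. It equals $-\langle d\theta,d\varphi\rangle_Y$, because the mean curvature vector is $i\nabla\theta$.

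(iii). Put $\varphi=\rho^2\hat\varphi$ and $V=\rho\widehat V$, where
\[
\widehat V=2\rho\hat\varphi\,iY+\sum_jv_j\,i\rho^{-1}\partial_jY .
\]
The first equation of \eqref{E:V} then holds. After division by $\rho^2$, the second is an equation for $v$ with bounded coefficients and uniformly invertible linear part. Finally
\[
\det(Y_\varphi,\partial_1Y_\varphi,\partial_2Y_\varphi)=\rho^2\det\big(Y+\rho\widehat V,\ \rho^{-1}\partial_1Y+\partial_1\widehat V,\ \rho^{-1}\partial_2Y+\partial_2\widehat V\big).\qedhere
\]
\end{proof}

\end{document}
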